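\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pc}{\pi_1^{\mathrm{cond}}}
\newcommand{\pl}{\pi_1^{\mathrm{loc}}}
\newcommand{\cons}{\mathrm{cons}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\dv}{\operatorname{div}}

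\begin{document}

\title[Varieties and their condensed fundamental groups]{Projective varieties over algebraically closed fields are determined by their condensed fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal projective variety of dimension at least two over an algebraically closed field of characteristic zero is determined, as a scheme, by its condensed fundamental group. No Galois action is given and no hyperbolicity is assumed: the variety may be simply connected. For a natural quotient of this group we show more, namely that its outer automorphisms are exactly the automorphisms of the scheme. In particular, the absolute Galois group of $\Q$ is the outer automorphism group of a geometric fundamental group of a single surface.
\end{abstract}

\maketitle

\section{Introduction}

How much a fundamental group remembers about a scheme depends on what is allowed as a covering space. Vakil and Wickelgren \cite{VW} build the universal cover and the fundamental group from inverse limits of finite \'etale maps. They notice that a map can be locally of this form without being so globally, and they close by asking whether another notion of covering space would give a group fine enough to characterize varieties, such as elliptic curves, that Grothendieck's anabelian conjectures leave out.

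There is now a natural candidate. Admitting all locally trivial objects for the pro-\'etale topology leads to the \emph{condensed fundamental group} $\pc(X)$, studied in \cite{HHL}. It is a condensed group, so it can record a quotient of a profinite group by a subgroup that is not closed. For normal $X$ its largest quasiseparated (``Hausdorff'') quotient is the \'etale fundamental group, but the group itself is bigger, and is nontrivial even for the complex affine line \cite[Thms.~1.8, 1.10]{HHL}. In this paper we show that from dimension two on, this bigger group remembers the entire variety, even over $\C$.

We also use a quotient $\pl(X)$ of $\pc(X)$ (Definition~\ref{d:loc}). Informally, it classifies those covers that are trivialized, over each local ring of $X$, by the universal cover of that ring in the sense of \cite{VW}.

\begin{theorem}\label{main}
Let $X$ and $Y$ be normal projective varieties over algebraically closed fields of characteristic zero, at least one of them of dimension $\geq 2$.
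\begin{enumerate}
\item[(a)] If $\pc(X)$ and $\pc(Y)$ are isomorphic condensed groups, then $X$ and $Y$ are isomorphic schemes.
\item[(b)] Every isomorphism $\pc(Y)\to\pc(X)$ descends to an isomorphism $\pl(Y)\to\pl(X)$, and the natural map
\[
\Isom_{\mathrm{Sch}}(Y,X)\longrightarrow \Isom\bigl(\pl(Y),\pl(X)\bigr)/\text{inner automorphisms}
\]
is a bijection.
\end{enumerate}
\end{theorem}

Thus a fundamental group distinguishes $\proj^2_\C$ from $\proj^1_\C\times\proj^1_\C$, and distinguishes any two complex abelian surfaces or K3 surfaces that are not conjugate under $\Aut(\C)$. The theorem is false for curves (\S\ref{ex:curves}).

The proof has four steps. (1) We present $\pc(X)$ as the absolute Galois group of the function field modulo finite products of inertia elements, and show by a probabilistic argument that a homomorphism into this quotient can be corrected to a homomorphism of profinite groups. The price is that all covers ramified at a certain finite set of points are lost (\S\ref{s:group}). (2) From what remains we recover the divisors that miss this finite set (\S\ref{s:div}). (3) We recover pencils of such divisors, and from them the function field (\S\ref{s:field}). (4) We repeat the argument on finite covers, to see that the resulting isomorphism of schemes induces the given isomorphism of groups (\S\ref{s:main}).

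We do not determine whether $\Out(\pc(X))$ equals $\Aut(X)$; the theorem shows that it has $\Aut(X)$ as a retract. The discussion in \cite{VW} also concerns rational points over number fields, and we prove nothing about that part of their question.

\subsection{Relation to earlier work}
The condensed homotopy type goes back to \cite{BS,BGH,HRS}, and we rely on its basic properties as established in \cite{HHL}; see also \cite{Mair}. Our presentation of $\pc$ was suggested by the treatment of the affine line in \cite{HHL}.

Anabelian theorems for varieties in characteristic zero, such as those of Mochizuki \cite{Mo} and Schmidt--Stix \cite{SS}, use both hyperbolicity and the action of an arithmetic Galois group. General normal varieties have been recovered from richer invariants. Voevodsky \cite{V1} uses the \'etale topos over a finitely generated field. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} use the Zariski topological space, for proper varieties of dimension at least two over uncountable algebraically closed fields of characteristic zero. These invariants come with the points and subvarieties already given, and a fundamental group does not.

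The idea that no Galois action is needed in dimension at least two is Bogomolov's. It was carried out for function fields over $\overline{\mathbb F}_p$ by Bogomolov--Tschinkel and Pop (see \cite{BT,Pop}), and over all algebraically closed fields in the recent preprint \cite{OAI}. Those results are birational and start from the absolute Galois group, or from its pro-$\ell$ abelian-by-central quotient. We cannot apply them, because step (1) only gives maps to fundamental groups of semilocal rings. We do follow their general plan, of finding valuations first and one-dimensional subfields second, and our use of the Steinberg relation is a variant of the method of rigid elements \cite{AEJ}. Fibrations are produced by a theorem of Totaro \cite{To}; see also \cite{BPS}.

The correction by majority vote in step (1) is the argument of Blum--Luby--Rubinfeld and Coppersmith \cite{BLR,BCLR}. Approximate homomorphisms have been used in a similar way to lift maps between non-Hausdorff quotients in descriptive set theory \cite{KR}.

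\subsection{Conventions}\label{conv}
A \emph{variety} is an integral normal projective scheme over an algebraically closed field of characteristic zero. The varieties $X$ and $Y$ have ground fields $k$ and $k'$, and function fields $K$ and $L$. ``Almost all'' means all but finitely many, and ``general'' means in a dense Zariski open set.

A \emph{finite set} $Z\subset X$ is a nonempty finite set of points, not necessarily closed, and $\oh_Z=\bigcap_{z\in Z}\oh_{X,z}$ is its semilocal ring. A closed subset \emph{avoids} $Z$ if it contains no point of $Z$. The generic point of a prime divisor $D$ is $\eta_D$. Since $Z$ lies in an affine open set and $k$ is infinite, prime avoidance gives the following facts.
\begin{enumerate}
\item[(P1)] If $u\in\oh_Z$, then $u-c\in\oh_Z^*$ for almost all $c\in k$. In particular $\oh_Z$ is additively generated by its units.
\item[(P2)] If $F\supset Z$ is finite, every element of $\oh_Z^*$ is a ratio of two elements of $\oh_F\cap\oh_Z^*$.
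\item[(P3)] If the closure of a point $w$ avoids $Z$, every element of $\oh_{X,w}/\mathfrak m_w^2$ lifts to some $u\in\oh_{Z\cup\{w\}}$ with $u,1-u\in\oh_Z^*$.
\end{enumerate}

\section{From inertia groups to fundamental groups, without taking closures}\label{s:group}

Let $\Gamma_X=\Gal(\overline K/K)$, and let $X^+$ be the normalization of $X$ in $\overline K$. The inertia group of a point of $X^+$ consists of the elements fixing the point and its residue field. Let $\cI_x$ be the union of the inertia groups above $x\in X$, and let $\cI=\bigcup_x\cI_x$.

For an element $g$ of a finite quotient $G$ of $\Gamma_X$, let $B_g\subset X$ be the image of the fixed scheme of $g$ on the corresponding normal cover. This is a closed set. We have $\gamma\in\cI_x$ if and only if $x\in B_g$ for the image $g$ of $\gamma$ in every finite quotient. Hence
\[
\cJ=\{(\gamma,x):\gamma\in\cI_x\}\subset\Gamma_X\times X^{\cons}
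\]
is closed, where $X^{\cons}$ is $X$ with its (profinite) constructible topology. So $\cI$ is compact, as is the set $\cI^n$ of products of $n$ elements of $\cI$.

We regard a filtered union of closed subsets of $\Gamma_X$ as a condensed set in the usual way: its points with values in a profinite set $S$ are the continuous maps from $S$ to a single member of the family. Then $\bigcup_n\cI^n$ is a normal condensed subgroup of $\Gamma_X$.

\begin{proposition}\label{presentation}
With base point $\Spec\overline K$, we have $\pc(X)=\Gamma_X/\bigcup_n\cI^n$.
\end{proposition}

\begin{proof}
Write $\Pi(T)$ for the condensed homotopy type of a quasicompact quasiseparated scheme $T$, and fix an extremally disconnected profinite set $S$. We use three facts from \cite{HHL}. First, $\Pi(T)$ is the classifying anima of the Galois category of $T$. Second, $\Pi$ satisfies descent for integral surjections \cite[Thm.~1.3]{HHL}. Third, $\pi_0\Pi(T)(S)$ is the set of continuous maps $S\to T^{\cons}$, modulo the equivalence relation generated by pointwise specialization \cite[Thm.~1.6]{HHL}.

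The local rings of $X^+$ are strictly henselian, so its \'etale and Zariski topoi agree. The $S$-points of its Galois category therefore form the poset of continuous maps $S\to(X^+)^{\cons}$ under specialization. The constant map to the generic point specializes to all others, so $\Pi(X^+)(S)$ is contractible.

Let $X_\bullet$ be the \v Cech nerve of $X^+\to X$. By descent, $\pc(X)(S)$ is generated by $\pi_0\Pi(X_1)(S)$, with one triangular relation for each element of $\pi_0\Pi(X_2)(S)$. The maps $\Gamma_X^j\times X^+\to X_j$ are surjective, and $S$ is projective among profinite sets. So each map $S\to X_j^{\cons}$ lifts to $\Gamma_X^j\times (X^+)^{\cons}$, and is a specialization of a map to the generic fibre $\Gamma_X^j$. Thus the generators come from $\Gamma_X(S)$, and the triangular relations give its group law.

It remains to see which generators are identified in $\pi_0\Pi(X_1)(S)$. The graphs of $\gamma,\gamma'\in\Gamma_X$ are closed in $X_1$, and they meet over $x\in X^+$ exactly when $\gamma^{-1}\gamma'$ lies in the inertia group of $x$. Using the projectivity of $S$ to choose such a point continuously, we see that the identifications are generated by $\gamma\sim\gamma'$ for $\gamma^{-1}\gamma'\in\cI(S)$. By projectivity again, $\cI(S)$ generates $\bigcup_n\cI^n(S)$.
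\end{proof}

For a finite set $Z$, let $M_Z$ be the closed subgroup of $\Gamma_X$ generated by the $\cI_z$ with $z\in Z$. It is normal, and $\Gamma_{X,Z}=\Gamma_X/M_Z$ is the \'etale fundamental group of $\Spec\oh_Z$.

\begin{definition}\label{d:loc}
We put $\pl(X)=\Gamma_X/\bigcup_{n,Z}\cI^nM_Z$. This is a quotient of $\pc(X)$, and also of each $\Gamma_{X,Z}$.
\end{definition}

\subsection{Correcting homomorphisms}
A homomorphism to $\pl(X)$ lifts to a map to $\Gamma_X$ that is multiplicative only up to a bounded number of inertia elements. The next two lemmas show that, after finitely many points are discarded, such errors are rare.

\begin{lemma}\label{measure}
Let $\mu$ be a finite, finitely additive measure on the constructible subsets of $X$, and let $\epsilon>0$. There is a finite set $Z$ such that $\mu(B)<\epsilon$ for every closed $B$ avoiding $Z$.
\end{lemma}

\begin{proof}
Otherwise choose closed sets $B_1,B_2,\dots$ of measure at least $\epsilon$, such that $B_j$ avoids the generic point of $X$ and the generic points of all intersections of earlier $B_i$. Any $\dim X+1$ of them have empty intersection. Hence $j\epsilon\leq\dim X\cdot\mu(X)$ for all $j$, which is absurd.
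\end{proof}

Let $H$ be a profinite group with its Haar probability measure. The Stone space $S_H$ of its measure algebra is extremally disconnected. A \emph{random element} of a profinite set $P$ is a continuous map $S_H\to P$. Equivalently, it is a compatible family of measurable maps from $H$ to the finite quotients of $P$, taken modulo null sets. Random elements lift along surjections of profinite sets, and pull back along measure-preserving maps.

\begin{lemma}\label{rare}
Let $\delta$ be a random element of $\cI^nM_{Z_0}$, and let $\epsilon>0$. There is a finite set $Z\supset Z_0$ such that, in every finite quotient of $\Gamma_{X,Z}$, the probability that $\delta\neq1$ is less than $\epsilon$.
\end{lemma}

\begin{proof}
Lift $\delta$ to a random element of $\cJ\times\dots\times\cJ\times M_{Z_0}$. This gives $n$ random points of $X^{\cons}$. Apply Lemma~\ref{measure} to the sum of their distributions, and add $Z_0$ to the resulting set. For a finite quotient $G$ of $\Gamma_{X,Z}$, the closed set $\bigcup_{g\neq1}B_g$ avoids $Z$. If $\delta\neq1$ in $G$, one of the $n$ points lies in this set.
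\end{proof}

\begin{proposition}\label{correct}
Let $H$ be a profinite group.
\begin{enumerate}
\item[(a)] Every homomorphism of condensed groups $\phi:H\to\pl(X)$ is induced by a continuous homomorphism $\psi:H\to\Gamma_{X,Z}$, for some finite set $Z$.
\item[(b)] Two continuous homomorphisms $H\to\Gamma_{X,Z}$ that induce the same map to $\pl(X)$ become equal after $Z$ is enlarged.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $x$ be the tautological random element of $H$, and lift $\phi(x)$ to a random element $\sigma(x)$ of $\Gamma_X$. The image $R\subset H\times\Gamma_X$ of $(x,\sigma(x))$ is closed and surjects onto $H$. On the profinite set of triples $(h_i,g_i)\in R$ with $h_1h_2=h_3$, the function $g_1g_2g_3^{-1}$ maps trivially to $\pl(X)$. It therefore takes values in a single set $\cI^nM_{Z_0}$.

Apply Lemma~\ref{rare} over $H\times H$ to $\sigma(x)\sigma(y)\sigma(xy)^{-1}$, with $\epsilon=1/10$, and compute in a finite quotient $G$ of the resulting $\Gamma_{X,Z}$. Fix $h\in H$. Each of the identities
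\[
\sigma(hx)\sigma(x^{-1}y)=\sigma(hy),\qquad \sigma(x)\sigma(x^{-1}y)=\sigma(y)
\]
fails with probability less than $1/10$. Together they give $\sigma(hx)\sigma(x)^{-1}=\sigma(hy)\sigma(y)^{-1}$. Since $x$ and $y$ are independent, $\sigma(hx)\sigma(x)^{-1}$ takes one value $\psi_G(h)$ with probability greater than $4/5$. Three such events have a common point, so
\[
\sigma(hh'x)\sigma(x)^{-1}=\sigma(hh'x)\sigma(h'x)^{-1}\cdot\sigma(h'x)\sigma(x)^{-1}
\]
shows that $\psi_G$ is a homomorphism. Its kernel is open, because $\sigma:H\to G$ agrees with a locally constant function off a set of measure less than $1/10$. The $\psi_G$ are compatible, and define $\psi:H\to\Gamma_{X,Z}$.

For $(h,g)\in R$, the random element $g\sigma(x)\sigma(hx)^{-1}$ lies in $\cI^nM_{Z_0}$. So $g\psi(h)^{-1}$ lies in the image of $\cI^n$ in each $G$, and hence in the image of $\cI^n$ in $\Gamma_{X,Z}$. Thus $\psi$ and $\phi$ give the same map to $\pl(X)$ on the cover $R$ of $H$.

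(b) Call the homomorphisms $\psi_1,\psi_2$, and apply Lemma~\ref{rare} with $\epsilon=1/2$ to a lift of $\psi_1(x)\psi_2(x)^{-1}$. In each finite quotient they then agree on a subgroup of measure greater than $1/2$, which must be $H$.
\end{proof}

\subsection{Consequences for isomorphisms}\label{setup}
Suppose first that $\pc(Y)\to\pc(X)$ is a homomorphism. By Proposition~\ref{correct}(a), the composite $\Gamma_Y\to\pl(X)$ is induced by some $\psi:\Gamma_Y\to\Gamma_{X,Z}$. By (b), $\psi$ kills any given inertia group once $Z$ is enlarged, and so it also kills the closed normal subgroup generated by it. Hence the homomorphism descends to $\pl(Y)\to\pl(X)$. Applying this to an isomorphism and its inverse proves the first assertion of Theorem~\ref{main}(b). The whole theorem is therefore reduced to the bijectivity in (b).

Now let $\phi:\pl(Y)\to\pl(X)$ be an isomorphism. Then $\phi$ and $\phi^{-1}$ are induced by continuous homomorphisms
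\begin{equation}\label{psi}
\psi:\Gamma_Y\to\Gamma_{X,Z_0},\qquad\psi':\Gamma_X\to\Gamma_{Y,W_0},
\end{equation}
where the finite sets $Z_0\subset X$ and $W_0\subset Y$ may be enlarged at will. They have two properties.
\begin{enumerate}
\item[(A)] For every finite $W\subset Y$ there is a finite $Z\supset Z_0$ such that $\psi(M_W)$ is trivial in $\Gamma_{X,Z}$. The same holds for $\psi'$.
\item[(B)] There are finite sets $W\supset W_0$ and $Z\supset Z_0$ such that $\psi'$ and $\psi$ descend to give maps
\[
\Gamma_Y\xrightarrow{\ \psi\ }\Gamma_{X,Z_0}\xrightarrow{\ \psi'\ }\Gamma_{Y,W}\xrightarrow{\ \psi\ }\Gamma_{X,Z}
\]
in which the composite of any two consecutive arrows is the natural projection.
\end{enumerate}
Indeed, (A) is Proposition~\ref{correct}(b) with $H=M_W$. For (B), use (A) and Proposition~\ref{correct}(b) to choose first $W$ and then $Z$.

\section{Recovering divisors}\label{s:div}

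Fix a prime $\ell$, and trivialize $\Z_\ell(1)$ over $k$ and $k'$. Put
\[
\widehat K=\varprojlim K^*/K^{*\ell^n}=H^1(\Gamma_X,\Z_\ell),\qquad
U_Z=\varprojlim\oh_Z^*/\oh_Z^{*\ell^n}=H^1(\Gamma_{X,Z},\Z_\ell)\subset\widehat K,
\]
and use the same notation for other function fields. We write these groups additively, with $[u]$ the class of a function $u$. Since $K^*/k^*$ is free abelian, $\widehat K$ is torsion-free, and $[u]=0$ only for constant $u$.

A prime divisor $D$ gives a valuation $v_D:\widehat K\to\Z_\ell$, which is nonzero on $U_Z$ exactly when $D$ avoids $Z$. A choice of uniformizer gives a leading coefficient map $s_D:\widehat K\to\widehat{k(D)}$. On $\ker v_D$ this is restriction to $D$. We call $\xi$ \emph{trivial along $D$} if $v_D\xi=0$ and $s_D\xi=0$.

Let $\psi:\Gamma_Y\to\Gamma_{X,Z}$ be any continuous homomorphism, and let $\theta=\psi^*:U_Z\to\widehat L$. If $u,1-u\in\oh_Z^*$, then $[u]$ and $[1-u]$ are pulled back from the free profinite group $\pi_1(\proj^1_k-\{0,1,\infty\})$. Hence
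\begin{equation}\label{steinberg}
\theta[u]\cup\theta[1-u]=0\quad\text{in }H^2(L,\Z/\ell^n)\text{ for all }n.
\end{equation}
For a prime divisor $E$ of $Y$, put $a(u)=v_E\theta[u]$ and $\rho(u)=s_E\theta[u]$. Taking the residue of \eqref{steinberg} along $E$ gives
\begin{equation}\label{tame}
a(u)\rho(1-u)=a(1-u)\rho(u).
\end{equation}

\begin{definition}
The map $\theta$ \emph{respects divisors} if, for every prime divisor $E$ with $v_E\theta\neq0$, there is a prime divisor $D$ avoiding $Z$ such that $v_E\theta$ is a multiple of $v_D$, and $\theta$ takes classes trivial along $D$ to classes trivial along $E$.
\end{definition}

Here is a criterion for this.

\begin{lemma}\label{local}
Let $r=\dim Y-1\geq1$. Suppose that for each prime divisor $E$ of $Y$:
\begin{enumerate}
\item[(i)] $a$ vanishes on $\oh_F^*$ for some finite $F\supset Z$;
\item[(ii)] for every finite $F\supset Z$ there are $u_1,\dots,u_r\in\oh_F^*$ with $\rho(u_1)\cup\dots\cup\rho(u_r)\neq0$ in $H^r(k'(E),\Z/\ell)$.
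\end{enumerate}
If $a\neq0$ for some $E$, then $\dim X\geq\dim Y$. If $\dim X=\dim Y$, then $\theta$ respects divisors.
\end{lemma}

\begin{proof}
Fix $E$ with $a\neq0$. Call a finite set $F\supset Z$ \emph{adapted} if $a$ vanishes on $\oh_F^*$. For such an $F$, let
\[
P=\{u\in\oh_F\cap\oh_Z^*:a(u)\neq0\}.
\]
This set is nonempty by (P2), and stable under multiplication by $\oh_F^*$. By (P1), its $k$-span $\mathfrak a$ is an ideal of $\oh_F$.

We claim that $\rho(b)=\rho(b')$ if $b,b'\in\oh_F^*$ are congruent modulo $\mathfrak a$. When $b'-b\in P$, this is \eqref{tame} for $u=b'/b$. In general, write $b'=b+\sum_{i=1}^mp_i$ with $p_i\in P$, and consider the open set of $c\in k^m$ for which $b+\sum c_ip_i\in\oh_F^*$. On this set, changing one coordinate does not change $\rho$. Any given point of the set can be moved to a general point one coordinate at a time, without leaving the set. This proves the claim.

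By (ii), $\rho$ is nonzero on $\oh_F^*$, so $\mathfrak a$ is a proper ideal. Let $w\in V(\mathfrak a)$. All elements of $P$ vanish at $w$, so $w$ is not the generic point and its closure avoids $Z$. By (P2), every element of $\oh_{Z\cup\{w\}}^*$ is a ratio of elements of $\oh_F\cap\oh_{Z\cup\{w\}}^*$, and these do not lie in $P$. So $Z\cup\{w\}$ is adapted.

Among the points $w$ with $Z\cup\{w\}$ adapted, choose one whose closure has the largest dimension, and take $F=Z\cup\{w\}$. By the previous paragraph, each point of $V(\mathfrak a)$ is then a generization of $w$, and so equals $w$. Thus $\oh_F/\mathfrak a$ is an Artinian local ring with residue field $k(w)$. Its principal units are divisible, so $\rho$ factors through $k(w)^*$.

By (P3) and the specialization of \eqref{steinberg} to $E$, the map $\rho$ induces a homomorphism
\[
K^M_r(k(w))/\ell\longrightarrow H^r(k'(E),\Z/\ell),
\]
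which is nonzero by (ii). The source is $H^r(k(w),\Z/\ell)$ by the norm residue theorem \cite{V2}, and this vanishes if $k(w)$ has transcendence degree less than $r$. Therefore $\dim X>\dim\overline{\{w\}}\geq\dim Y-1$.

If the dimensions are equal, then $w=\eta_D$ for a prime divisor $D$, and $a$ is a multiple of $v_D$ because it kills $\oh_F^*$. Let $\xi\in U_Z$ be trivial along $D$. By (P3), it can be represented modulo $\ell^n$ by some $u\in\oh_F^*$ with $u|_D=1$, and then $\rho(u)=0$. As $n$ is arbitrary, $\theta\xi$ is trivial along $E$.
\end{proof}

We name the data used in the next section, since we will need them for finite covers as well.

\begin{definition}
Let $X$ and $Y$ have the same dimension $d\geq2$. A \emph{matching} of $X$ with $Y$ consists of homomorphisms \eqref{psi} and finite sets $W,Z$ satisfying (B), such that $\theta=\psi^*:U_{Z_0}\to\widehat L$ and $\theta'=\psi'^*:U_{W_0}\to\widehat K$ both respect divisors.
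\end{definition}

Property (B) implies
\begin{equation}\label{inverse}
\theta'(U_W)\subset U_{Z_0},\quad\theta\theta'=1\text{ on }U_W,\qquad
\theta(U_Z)\subset U_W,\quad\theta'\theta=1\text{ on }U_Z.
\end{equation}

\begin{proposition}\label{matching}
If $X$ or $Y$ has dimension at least two, the data obtained from $\phi$ in \S\ref{setup} form a matching.
\end{proposition}

\begin{proof}
Suppose $\dim Y\geq2$. We check the hypotheses of Lemma~\ref{local} for $\theta$ on $U_{Z_0}$. Hypothesis (i) is (A) for the set $\{\eta_E\}$.

For (ii), use (A) to choose a finite set $W_1\supset W\cup\{\eta_E\}$ with $\theta'(U_{W_1})\subset U_F$. Choose a smooth closed point $e$ of $E$ outside $W_1$. By (P3) there are $u_1',\dots,u_r'\in\oh_{W_1}^*$ that restrict to local parameters of $E$ at $e$. The cup product of these restrictions has a nonzero iterated residue modulo $\ell$. By \eqref{inverse}, we may take for $u_i\in\oh_F^*$ a representative of $\theta'[u_i']$ modulo $\ell$.

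Some $v_E\theta$ is nonzero, again by \eqref{inverse}. So $\dim X\geq\dim Y\geq2$. The same argument applies to $\phi^{-1}$. Hence the dimensions are equal and both maps respect divisors. The case $\dim X\geq2$ is symmetric.
\end{proof}

\begin{lemma}\label{bijection}
Given a matching, there is an injection $D\mapsto D'$ from prime divisors of $X$ avoiding $Z$ to prime divisors of $Y$ avoiding $W$, and there are units $\epsilon_D\in\Z_\ell^*$, such that
\[
v_{D'}\theta=\epsilon_Dv_D,\qquad v_D\theta'=\epsilon_D^{-1}v_{D'}.
\]
The map $\theta$ takes classes trivial along $D$ to classes trivial along $D'$, and $\theta'$ does the reverse. If $E$ is not of the form $D'$, then $v_E\theta$ vanishes on $U_Z$.
\end{lemma}

\begin{proof}
On $U_Z$ we have $v_D\theta'\theta=v_D\neq0$. So $v_D\theta'=\epsilon'v_{D'}$ for some prime divisor $D'$, which avoids $W$ because $v_{D'}$ is nonzero on $\theta(U_Z)\subset U_W$. Next, $v_{D'}\theta=\epsilon v_{D_1}$ for some $D_1$. Then $\epsilon\epsilon'v_{D_1}=v_D$ on $U_Z$, so $D_1=D$ and $\epsilon\epsilon'=1$ by (P3). This proves everything but the last sentence.

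If $v_E\theta$ is nonzero on $U_Z$, then $E$ avoids $W$, and $v_E\theta$ is a multiple of $v_D$ for some $D$ avoiding $Z$. On $U_W$, the valuation $v_E=v_E\theta\theta'$ is then a multiple of $v_{D'}$. So $E=D'$ by (P3).
\end{proof}

\section{Recovering the function field}\label{s:field}

Throughout this section we fix a matching. Our goal is the following statement.

\begin{proposition}\label{field}
There are a field embedding $J:K\to L$ and a unit $\lambda\in\Z_\ell^*$ such that $\theta[u]=\lambda[Ju]$ for all $u\in\oh_Z^*$. The embedding takes constants to constants and nonconstant functions to nonconstant functions.
\end{proposition}

\subsection{Pencils}
Call a nonconstant $t\in K$ \emph{primitive} if $k(t)$ is algebraically closed in $K$. By Bertini's theorem, almost all fibres of such a function are prime divisors. Classes pulled back from a curve can be recognized on fibres:

\begin{lemma}\label{fibres}
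Let $L_0\subset L$ be the function field of a curve $C$, algebraically closed in $L$. If $\xi\in\widehat L$ is trivial along infinitely many prime fibres of $Y\dashrightarrow C$, then $\xi\in\widehat{L_0}$.
\end{lemma}

\begin{proof}
Represent $\xi$ modulo $\ell^n$ by a function $f$. The cover obtained by taking an $\ell^n$-th root of $f$ splits over infinitely many fibres. The number of geometric components of the fibres is constant over a dense open subset of $C$, so the cover splits over the geometric generic fibre. Thus $f$ is an $\ell^n$-th power in $L\overline{L_0}$. By Kummer theory its class lies in the subgroup $L_0^*/L_0^{*\ell^n}$ of $L^*/L^{*\ell^n}$. Now take the limit over $n$.
\end{proof}

We will use Totaro's theorem \cite[Thm.~2.1]{To}: on a smooth projective variety, three pairwise disjoint, connected, nonzero effective divisors with proportional numerical classes are rational multiples of fibres of a morphism, with connected fibres, to a smooth curve. It is stated over $\C$, and holds over $k'$ by the Lefschetz principle.

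\begin{lemma}\label{pencil}
Let $t\in\oh_Z$ be primitive, and let $A=\{c\in k:t-c\in\oh_Z^*\}$. There are a primitive $t'\in L$, a unit $\lambda_t\in\Z_\ell^*$ and an injection $\alpha:A\to k'$ such that
\[
\theta[t-c]=\lambda_t[t'-\alpha(c)]\qquad\text{for all }c\in A.
\]
\end{lemma}

\begin{proof}
Let $D_c$ be the divisor $t=c$ on $X$. Let $A^\circ$ be the set of $c\in A$ with $D_c$ prime; it contains almost all of $k$. Put $\xi_c=\theta[t-c]$ for $c\in A$, and $E_c=D_c'$ for $c\in A^\circ$. By Lemma~\ref{bijection}, $\xi_c$ has nonzero valuation along only finitely many prime divisors of $Y$, and it is trivial along $E_b$ for $b\neq c$. By \eqref{steinberg} applied to $(t-c)/(b-c)$, we have $\xi_b\cup\xi_c=0$.

\emph{Step 1: the $E_c$ are fibres of a map to a curve.} Choose distinct $c_1,c_2,c_3\in A^\circ$, and write $\xi_i=\xi_{c_i}$. Take a projective resolution $\widetilde Y\to Y$ on which the divisors of the $\xi_i$ are supported on a simple normal crossings divisor. For a prime divisor $B$ of $\widetilde Y$, put $v(B)=(v_B\xi_1,v_B\xi_2,v_B\xi_3)$, and let $\Sigma$ be the union of the $B$ with $v(B)\neq0$.

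Suppose that two components $B,B_1$ of $\Sigma$ meet. Since $\xi_i\cup\xi_j=0$, the class $(v_B\xi_i)\xi_j-(v_B\xi_j)\xi_i$ is trivial along $B$. Computing the order of its restriction along $B\cap B_1$ shows that its valuation along $B_1$ is zero. So $v(B)$ and $v(B_1)$ are proportional. Now $v(E_{c_i})$ is a nonzero multiple of the $i$-th coordinate vector. Hence the three divisors $E_{c_i}$ lie in distinct connected components $\Sigma_i$ of $\Sigma$.

Pair divisors on $\widetilde Y$ by intersecting them with $d-2$ ample classes. The divisor of $\xi_i$ is numerically trivial with $\Z_\ell$ coefficients. So its part $\Delta_i\neq0$ on $\Sigma_i$ is orthogonal to every component of $\Sigma_i$, and the intersection matrix of $\Sigma_i$ is degenerate. Take a nonzero integral vector in its kernel and replace the coefficients by their absolute values. This gives a nonzero effective divisor $N_i$ on $\Sigma_i$ with $N_i^2\geq0$. As $N_i\cdot N_j=0$ for $i\neq j$, the Hodge index theorem shows that the $N_i$ are numerically proportional. In particular $N_i$ is orthogonal to every component of the connected set $\Sigma_i$, so its support is all of $\Sigma_i$.

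Totaro's theorem now gives a morphism $\widetilde Y\to C$ with connected fibres, such that each $\Sigma_i$ is the support of a fibre. By Zariski's lemma, $\Delta_1$ is a nonzero $\Q_\ell$-multiple of that fibre. For $c\in A^\circ-\{c_1\}$, the class $\xi_1$ is trivial along $E_c$, so its divisor pulls back to zero on the normalization of $E_c\subset\widetilde Y$. Thus $E_c$ misses $\Sigma_1$ and lies in a fibre. It follows that almost all $E_c$ are entire reduced fibres. Fix one of these, $E_{c_0}$.

Let $L_0=k'(C)$. Lemma~\ref{fibres} gives $\xi_c\in\widehat{L_0}$ for every $c\in A$. Conversely, suppose that $\zeta\in\widehat{L_0}\cap U_W$ has a finitely supported divisor on $C$. Then $\zeta$ is trivial along almost all $E_c$, so $\theta'\zeta$ is trivial along almost all $D_c$. By Lemma~\ref{fibres} on $X$,
\begin{equation}\label{back}
\theta'\zeta\in\widehat{k(t)}.
\end{equation}

\emph{Step 2: $C$ is rational.} Since $E_{c_0}$ avoids $W$, functions on $C$ with poles only below $E_{c_0}$ lie in $\oh_W$. So $\Spec\oh_W$ maps to $C$, and $H^1(C,\Z_\ell)\subset U_W$. A class $\zeta\in H^1(C,\Z_\ell)$ has valuation zero along every prime divisor. The same is true of $\theta'\zeta$, because $\theta'$ respects divisors. By \eqref{back}, $\theta'\zeta$ is an everywhere unramified class on $\proj^1$, hence zero. So $\zeta=\theta\theta'\zeta=0$, and $C$ has genus zero.

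\emph{Step 3: each fibre goes to a single fibre.} Choose a coordinate $s$ on $C$ with polar divisor $E_{c_0}$. Put $u_c=(t-c)/(t-c_0)$ for $c\in A-\{c_0\}$, and $u_\infty=1/(t-c_0)$. For each of these functions, $\theta[u_c]$ is a finite sum $\sum_{p\in k'}n_p[s-p]$. Its valuation along $E_{c_0}$ shows that $\sum n_p$ is the unit $\lambda_t:=\epsilon_{D_{c_0}}$.

Suppose $n_p\neq0$. By Lemma~\ref{bijection}, every component of the fibre $s=p$ on $Y$ is $D'$ for a component $D$ of $D_c$. In particular $s-p\in\oh_W^*$. The class $\theta'[s-p]$ has nonzero valuation along one component of $D_c$, and hence, by \eqref{back}, along all of them. So $D'$ lies in the fibre $s=p$ for \emph{every} component $D$ of $D_c$. This determines $p=p(c)$, and so $\theta[u_c]=\lambda_t[s-p(c)]$.

The points $p(c)$ are distinct, since $\theta$ is injective on $U_Z$. The lemma follows with $t'=1/(s-p(\infty))$, $\alpha(c_0)=0$ and $\alpha(c)=1/(p(c)-p(\infty))$.
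\end{proof}

Let $\cR$ be the set of primitive $t$ with $t,1-t\in\oh_Z^*$. There are many such functions:

\begin{lemma}\label{large}
Given finitely many pairs $(b_1,b_0)\in\oh_Z^*\times\oh_Z$ and finitely many primitive functions $t_i$, there is an $h\in\oh_Z^*$ such that each $b_1h+b_0$ lies in $\cR$ and is algebraically independent of each $t_i$.
\end{lemma}

\begin{proof}
Take $h=c\,q/q_0$, where $c$ is a general constant and $q,q_0$ are general forms of large degree in a projective embedding of $X$. The conditions at $Z$ then hold. The polar divisor of $b_1h+b_0$ is the prime divisor $q_0=0$ plus a divisor of bounded degree.

If $b_1h+b_0$ factors as a rational map to a curve followed by a function of degree $e$, then its polar divisor is a sum of $e$ fibres, all of the same degree. One of them contains $q_0=0$, which accounts for more than half of the total degree. So $e=1$, and $b_1h+b_0$ is primitive. Two algebraically dependent primitive functions generate the same field, so their fibres have the same degree. This excludes dependence on $t_i$.
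\end{proof}

Below, ``$h$ large'' means that $h$ is chosen by this lemma for the finitely many expressions at hand.

\begin{lemma}
The unit $\lambda=\lambda_t$ does not depend on $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{large}, it suffices to compare two algebraically independent primitive functions $t_1,t_2\in\oh_Z$. For general $b\in k$, the function $t_2-t_1-b$ lies in $\oh_Z^*$, and its zero divisor has a component $D$ on which $t_1$ is nonconstant. For almost all $c$, the classes $[t_1-c]$ and $[t_2-b-c]$ have the same nonzero restriction to $D$. By Lemma~\ref{bijection} and \eqref{inverse}, the classes
\[
\lambda_{t_1}[t_1'-\alpha_1(c)]\qquad\text{and}\qquad\lambda_{t_2}[t_2'-\alpha_2(b+c)]
\]
have the same nonzero restriction to $D'$. For almost all $c$, both functions have reduced zero divisors on the normalization of $D'$, sharing no component with either polar divisor. Comparing orders at a zero gives $\lambda_{t_1}=\lambda_{t_2}$.
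\end{proof}

\subsection{Addition and multiplication}
We can now assemble the pencils.

\begin{proof}[Proof of Proposition~\ref{field}]
For $t\in\cR$, normalize $t'$ in Lemma~\ref{pencil} so that $\alpha(0)=0$ and $\alpha(1)=1$. This gives a primitive function $j(t)\in L$, uniquely determined by
\[
\theta[t]=\lambda[j(t)],\qquad\theta[1-t]=\lambda[1-j(t)].
\]
In particular $j(1-t)=1-j(t)$. We claim that
\begin{equation}\label{mult}
j(uv)=j(u)j(v)\qquad\text{for }u\in\cR\text{ and }v=bh,\text{ with }b\in\oh_Z^*\text{ and }h\text{ large.}
\end{equation}
Write $u'=j(u)$ and $v'=j(v)$. These are algebraically independent. Otherwise $v'\in k'(u')$, and $[v']$ would be trivial along $D'$ for almost all fibres $D$ of $u$. Applying $\theta'$ would make $v$ constant on almost all fibres of $u$, contrary to the choice of $h$.

Since $h$ is large, $v$, $uv$ and $g=u(1-v)/(u-1)$ all lie in $\cR$, and $1-g=(uv-1)/(u-1)$. A class in $\widehat L$ determines a function up to a constant, so there are $c,c_1,c_2\in k'^*$ with
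\[
j(uv)=cu'v',\qquad j(g)=c_1\frac{u'(1-v')}{u'-1},\qquad1-j(g)=c_2\frac{cu'v'-1}{u'-1}.
\]
Thus $u'-1-c_1u'+c_1u'v'=c_2cu'v'-c_2$. This forces $c_1=c_2=c=1$, and proves \eqref{mult}.

For $b\in\oh_Z^*$, put $J(b)=j(bv)/j(v)$, where $v$ is any function with $v,bv\in\cR$. Given two choices $v_1,v_2$, formula \eqref{mult} gives
\[
j(bv_1)j(v_2)j(h)=j(bv_1v_2h)=j(bv_2)j(v_1)j(h)
\]
for $h$ large, so $J(b)$ is well defined. It follows that $J$ is multiplicative, extends $j$, and satisfies $\theta[b]=\lambda[Jb]$.

Applying $J$ to $1-t=-t(1-1/t)$, with $t\in\cR$, gives $J(-1)=-1$. Hence $J(x+y)=J(x)+J(y)$ whenever $x,y\in\oh_Z^*$ and $-x/y\in\cR$. Suppose that units $b_1,\dots,b_m$ have sum zero. Adding them one at a time to a large $h$, we get $J(h)=J(h)+\sum J(b_i)$. By (P1), $J$ therefore extends to a ring homomorphism $\oh_Z\to L$.

The formula $\theta[b]=\lambda[Jb]$ and the injectivity of $\theta$ on $U_Z$ show that a unit $b$ is constant if and only if $Jb$ is. By (P1) the same holds for all elements of $\oh_Z$. So $J$ is injective, and extends to $K$.
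\end{proof}

The embedding is unique, in the following sense.

\begin{lemma}\label{unique}
Let $J_1,J_2:K\to L$ be field embeddings taking nonconstant functions to nonconstant functions. Suppose that $\lambda_1[J_1u]=\lambda_2[J_2u]$ for all $u\in\oh_F^*$, where $F$ is a finite set and $\lambda_1,\lambda_2\in\Z_\ell^*$. Then $J_1=J_2$ and $\lambda_1=\lambda_2$.
\end{lemma}

\begin{proof}
Let $t\in\oh_F$ be nonconstant, and put $t_i=J_it$. For almost all $c\in\Q$ we have $\lambda_1\dv(t_1-c)=\lambda_2\dv(t_2-c)$, and both zero divisors are reduced and share no component with either polar divisor. So $\lambda_1=\lambda_2$, and the zero divisors coincide. Then $t_1-t_2$ vanishes along infinitely many prime divisors, and is zero.
\end{proof}

\section{Isomorphisms of fundamental groups}\label{s:main}

Return to the isomorphism $\phi$ of \S\ref{setup}, under the hypotheses of Theorem~\ref{main}. Propositions~\ref{matching} and~\ref{field} give an embedding $J:K\to L$.

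\begin{proposition}\label{scheme}
The embedding $J$ is induced by an isomorphism of schemes $f:Y\to X$.
\end{proposition}

\begin{proof}
For any finite $W_1\subset Y$, property (A) gives a finite $F\supset Z$ with $\theta(U_F)\subset U_{W_1}$. For $u\in\oh_F^*$, the divisor of $Ju$ then avoids $W_1$. By normality and (P1),
\begin{equation}\label{regular}
J(\oh_F)\subset\oh_{W_1}.
\end{equation}
The inverse of $\phi$ similarly gives $J':L\to K$ and a unit $\lambda'$. By \eqref{inverse} and \eqref{regular}, we have $\lambda\lambda'[J'Ju]=[u]$ on $\oh_F^*$ for $F$ large enough. Lemma~\ref{unique} gives $J'J=1$ and $\lambda\lambda'=1$, and likewise $JJ'=1$. So $J$ defines a birational map over an isomorphism of ground fields. By \eqref{regular} with $W_1=\{y\}$, it is regular at every point $y$. The same is true of its inverse.
\end{proof}

So far we know that $\phi$ and $f_*$ agree, up to a scalar, on Kummer classes. To compare them as homomorphisms we pass to finite covers. Composing $\phi$ with $f_*^{-1}$, we may assume that $X=Y$ and $J=1$. Enlarge $Z_0$ and $W_0$ so that
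\begin{equation}\label{scalar}
\theta[u]=\lambda[u]\ \text{ on }\oh_{Z_0}^*,\qquad\theta'[u]=\lambda^{-1}[u]\ \text{ on }\oh_{W_0}^*,
\end{equation}
and then choose $W$ and $Z$ as in (B).

Let $K_Z$ be the fixed field of $M_Z$, and let $K_1\subset K_Z$ be a finite Galois extension of $K$. Let $L_1$ be the fixed field of the kernel of the composite of $\psi$ with $\Gamma_{X,Z_0}\to\Gal(K_1/K)$. Let $X_1$ and $Y_1$ be the normalizations of $X$ in $K_1$ and $L_1$. They are \'etale over $Z$ and $W$ respectively, so taking preimages of our four finite sets does not change the subgroups $M_{Z_0},M_Z,M_{W_0},M_W$. Therefore $\psi$ and $\psi'$ restrict to homomorphisms for $X_1$ and $Y_1$ that satisfy (B).

Property (A) is not visibly inherited, since the covers ramify elsewhere. The next lemma replaces it.

\begin{lemma}\label{covers}
These restrictions form a matching of $X_1$ with $Y_1$.
\end{lemma}

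\begin{proof}
We check the hypotheses of Lemma~\ref{local} for $\theta$. The argument uses only \eqref{scalar}, so it applies equally to $\theta'$. Let $E$ be a prime divisor of $Y_1$, with image $D$ in $X$. Let $\oh_1$ be the integral closure of $\oh_{Z_0}$ in $K_1$, and let $R=\oh_{Z_0\cup\{\eta_D\}}\subset K$. We view $\chi=(a,\rho)$ as a homomorphism from $\oh_1^*$ to a $\Q_\ell$-vector space. By \eqref{scalar},
\[
\chi(c)=(0,\lambda[c|_E])\qquad\text{for }c\in R^*.
\]
For (ii), use (P3) to choose elements of $R^*$ that are units at the image of $F$ and restrict to local parameters of $D$ at a general point. The map $E\to D$ is \'etale above that point, so their cup product on $E$ is nonzero.

For (i), it suffices to show that $a(u)=0$ for every unit $u$ of the integral closure of $R$ in $K_1$. Suppose that $a(u)\neq0$. We will use \eqref{tame} in the following homogeneous form:
\begin{quote}
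$(*)$ If $x,y,x+y\in\oh_1^*$ and $a$ is not constant on these three elements, then their images under $\chi$ are collinear. If moreover two of them have the same value of $a$, then those two have the same value of $\chi$.
\end{quote}

Choose $x\in R$, nonconstant on $D$, with $x,x-1\in R^*$. Then $\chi(1),\chi(x),\chi(x-1),\chi(u)$ are affinely independent. Multiply $u$ by a general constant, so that $u+1,u+x\in\oh_1^*$. By $(*)$, the point $\chi(u+1)$ lies on the line through $\chi(u)$ and $\chi(1)$, and $\chi(u+x)$ lies on the line through $\chi(u)$ and $\chi(x)$.

If $a(u+1)=0$, then $\chi(u+1)=0$ by $(*)$. If $a(u+1)\neq0$, then $\chi(u+1)$, $\chi(u+x)$ and $\chi(x-1)$ are collinear. The last point is outside the plane of the two lines, so $\chi(u+1)=\chi(u+x)=\chi(u)$, and $\chi(1+1/u)=0$. Replacing $u$ by $1/u$ if necessary, we may thus assume that $\chi(1+u)=0$.

Let $V\subset R$ be a finite-dimensional subspace containing $1$ and $x$. For a general polynomial $p=c_0+\dots+c_nT^n$ with coefficients in $V$, we have $c_i\in R^*$ and $p(u)\in\oh_1^*$. We claim that
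\begin{equation}\label{poly}
\chi(p(u))=\chi(c_0).
\end{equation}
We use induction on $n$, the case $n=0$ being clear. Write $p=c_n(1+T)^n+q$, where $q$ is general of degree $n-1$. At $u$, the two summands have images $\chi(c_n)$ and $\chi(c_0-c_n)$. These are distinct and both have $a=0$, so $a(p(u))=0$ by $(*)$. Next write $p=c_0+Tq_1$. By induction $a(uq_1(u))=a(u)\neq0$, so a second use of $(*)$ gives \eqref{poly}.

Finally, let $m\in R[T]$ be the characteristic polynomial of $u$ over $K$, so that $m(0)\in R^*$. Take $V$ to contain its coefficients, and take $n=\deg m$. For general $p$, formula \eqref{poly} applies to both $p$ and $p+m$, which agree at $u$. So $\chi(c_0)=\chi(c_0+m(0))$. This says that $m(0)/c_0$ is constant on $D$ for general $c_0\in V$, which is false because $V$ contains $1$ and $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \S\ref{setup}, only the bijectivity in (b) remains. For surjectivity, keep the notation above. Lemma~\ref{covers} and Proposition~\ref{field} give embeddings $J_1:K_1\to L_1$ that induce $\theta$ up to a unit. By Lemma~\ref{unique}, they restrict to the identity on $K$, and are compatible as $K_1$ grows. So they define a $K$-embedding $K_Z\to\overline K$, that is, an element $\tau\in\Gamma_{X,Z}$.

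For $\gamma\in\Gamma_X$, pullback of Kummer classes along $\psi$ satisfies $\theta[\psi(\gamma)u]=\gamma\,\theta[u]$. Lemma~\ref{unique} therefore gives $J_1\circ\psi(\gamma)=\gamma\circ J_1$. Thus $\psi(\gamma)=\tau^{-1}\gamma\tau$ in $\Gamma_{X,Z}$, and $\phi$ is inner. So the original isomorphism is $f_*$ up to an inner automorphism.

For injectivity, let $f$ be an automorphism of $X$ such that $f_*$ is inner on $\pl(X)$. By Proposition~\ref{correct}(b), $f_*:\Gamma_X\to\Gamma_{X,Z}$ is conjugate to the projection for some $Z$. Then $[f^*u]=\lambda[u]$ for all $u\in\oh_Z^*$, where the unit $\lambda$ comes from the action of $f$ on roots of unity. By Lemma~\ref{unique}, $f$ is the identity.
\end{proof}

The rest of the paper consists of examples.

\subsection{The absolute Galois group of $\Q$}
If $X_0$ is a geometrically integral normal projective scheme over $\Q$ of dimension at least two, the theorem gives
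\[
\Out\bigl(\pl(X_{0,\Qbar})\bigr)=\Aut_{\Qbar}(X_{0,\Qbar})\rtimes\Gal(\Qbar/\Q).
\]
For the projective plane this is $\mathrm{PGL}_3(\Qbar)\rtimes\Gal(\Qbar/\Q)$. For a smooth quintic surface with no nontrivial geometric automorphisms, which exists by \cite{Poo}, it is exactly $\Gal(\Qbar/\Q)$.

\subsection{Other ground fields}
Let $X_0$ be a geometrically integral normal projective scheme of dimension at least two over any field $k_0$ of characteristic zero, and let $X$ be its base change to $\overline{k_0}$. The proof of Proposition~\ref{presentation} applies to $X_0$ and gives the same set $\cI$. So $\pc(X)$ is the kernel of $\pc(X_0)\to\Gal(\overline{k_0}/k_0)$. The pair $\pc(X)\subset\pc(X_0)$ determines the scheme $X_0$. Indeed, it determines $X$ and the image of $\Gal(\overline{k_0}/k_0)$ in $\Out(\pl(X))=\Aut(X)$, and $X_0$ is the quotient of $X$ by that image.

\subsection{Curves}\label{ex:curves}
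The dimension hypothesis cannot be dropped. A homeomorphism between two compact Riemann surfaces identifies their finite branched covers. It therefore gives an isomorphism between the absolute Galois groups of their function fields that preserves inertia. By Proposition~\ref{presentation}, the condensed fundamental group of a smooth complex projective curve depends only on its genus.

One extra dimension removes the difficulty. An elliptic curve $E$ is the Albanese variety of $E\times\proj^1$, so it is determined as a scheme by $\pc(E\times\proj^1)$. An abelian variety of larger dimension is determined by its own condensed fundamental group.

\end{document}
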